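\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\e}{\mathbf e}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step #1.}}

\title{\bf Circular $(s,t)$-Furstenberg Sets beyond the Bound $(5s+t)/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every circular $(s,t)$-Furstenberg set in $\R^2$ has Hausdorff dimension at least
$$\min\Big\{s+t,\ \frac{3s+t}2,\ \frac{16s}9+\frac t3,\ 1+s\Big\},\qquad 0<s\le1,\quad 0<t\le3.$$
This implies a conjecture of Green, Harris, Ou, Ren and Tammen, and exceeds their conjectured bound whenever $s<t<3-2s$. The estimate is sharp if $t\le 5s/3$ or $t\ge 3-7s/3$, and hence for all $t$ if $s\ge3/4$.
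\end{abstract}

\section{Introduction}

Write $S(z)$ for the circle with centre $x$ and radius $r$, where $z=(x,r)\in\R^2\times(0,\infty)$. A set $F\subset\R^2$ is a \emph{circular $(s,t)$-Furstenberg set} if, for some $K\subset\R^2\times(0,\infty)$,
$$\dimH K\ge t\qquad\text{and}\qquad \dimH(F\cap S(z))\ge s\quad\text{for all }z\in K.$$

Replacing circles by lines gives the linear $(s,t)$-Furstenberg sets, whose study goes back to Wolff \cite{W99}. Building on work of Orponen and Shmerkin \cite{OS}, Ren and Wang \cite{RW} proved that their smallest possible dimension is
\begin{equation}\label{linear}
\min\Big\{s+t,\ \frac{3s+t}2,\ 1+s\Big\}.
\end{equation}
Orponen, Py\"or\"al\"a and Yi \cite{OPY} extended this lower bound to transversal families of curves. Circles can be tangent to each other, so their theorem does not cover circles.

For circles, the case $s=1$ is due to Wolff \cite{W97,W00}; see also \cite{KOV}. Liu \cite{Liu} obtained the first bounds for $s<1$, namely $\max\{t/3+s,(2s-1)t+s\}$ for $0<s,t\le1$, and conjectured that the sharp bound for $t=1$ is $(3s+1)/2$. F\"assler, Liu and Orponen \cite{FLO} proved the sharp bound $s+t$ for $t\le s$, which Zahl \cite{Z} extended to more general curves. Green, Harris, Ou, Ren and Tammen \cite{GHORT} proved the bounds $\min\{4s+t-3,1+s\}$ and $\min\{2s+2t/3-1,1+s\}$, and conjectured that
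\begin{equation}\label{conj}
\dimH F\ge\min\Big\{s+t,\ \frac{5s+t}3,\ 1+s\Big\}.
\end{equation}
Recently Xie \cite{X} confirmed \eqref{conj} for $t\ge3-2s$. As far as we know, it has remained open in the whole range $s<t<3-2s$. Our result is the following.

\begin{thm}\label{main}
Let $0<s\le1$ and $0<t\le3$. Every circular $(s,t)$-Furstenberg set $F\subset\R^2$ satisfies
\begin{equation}\label{bound}
\dimH F\ge \Gamma(s,t):=\min\Big\{s+t,\ \frac{3s+t}2,\ \frac{16s}9+\frac t3,\ 1+s\Big\}.
\end{equation}
\end{thm}

The bound \eqref{bound} implies \eqref{conj}, and is strictly larger when $s<t<3-2s$. Its third term matters only when $5s/3<t<3-7s/3$. Outside this range the theorem is sharp, by Example \ref{ex}. Thus it solves the circular Furstenberg problem for $s\ge3/4$ and proves Liu's conjecture for $s\ge3/5$. The proof also applies to sine waves and other cinematic families; see Remark \ref{graphs}.

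We split Theorem \ref{main} into a geometric statement and a real-variable statement, linked by the following notion.

\begin{defn}\label{profile}
An \emph{$(s,t,\alpha)$-profile} consists of a Lipschitz function $\psi(a,b)$ on $[0,\infty)\times\R$ and measurable functions $d_*,d_0,d_1,d_2\colon(0,\infty)\times\R\to[0,1]$ and $\omega\colon[0,1]\to[0,1]$ such that:
\begin{itemize}
\item[(A)] $\psi(0,b)=0$ for $b\le0$, $\psi(0,b)\ge tb$ for $0\le b\le1$, $\psi(1,1)\le\alpha$, and $\int_0^a\omega\ge sa$ for $0\le a\le1$.
\item[(B)] $\partial_b\psi=d_0+d_1+d_2$ and $\partial_a\psi=d_*-d_1-2d_2$ almost everywhere.
\item[(C)] $\sum_{j=k}^2(\partial_a+j\partial_b)d_j\le0$ as a distribution on $\{a>0\}$, for $k=0,1,2$.
\item[(D)] At almost every $(a,b)\in(0,1)^2$ we have $d_*\ge\omega(a)$ and, for $i=0,1$,
$$\omega(a)>0\ \text{ and }\ d_{i+1}>0\quad\Longrightarrow\quad d_i\ge\min\{1,d_{i+1}+\omega(a)\}.$$
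\end{itemize}
\end{defn}

\begin{thm}\label{geo}
If some circular $(s,t)$-Furstenberg set has Hausdorff dimension less than $\alpha$, then an $(s',t',\alpha)$-profile exists for all $0<s'<s$ and $0<t'<t$.
\end{thm}

\begin{thm}\label{real}
If $s,t>0$ and an $(s,t,\alpha)$-profile exists, then $\alpha\ge\Gamma(s,t)$.
\end{thm}

Theorem \ref{main} follows from these two theorems and the continuity of $\Gamma$.

Here is an informal account of the proofs. Discretise $F$ at a scale $\delta$. Then $\delta^{-\psi(a,b)}$ counts the distinct curved $\delta^a\times\delta^b$ rectangles that follow one of the circles near a point of $F$. So $\psi(0,\cdot)$ counts circles and $\psi(1,1)$ counts points. We obtain $\psi$ from a submodular function of four variables, in which position, height, slope and curvature are each measured to their own precision. Its partial derivatives are $d_*,d_0,d_1,d_2$, and submodularity gives (C). Over a short range of scales, the pairs (height, slope) and (slope, curvature) both behave like the coefficients of lines. The Ren--Wang theorem then gives (D).

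For Theorem \ref{real}, regard $a$ as time and $b$ as position. By (C), $d_j$ is the density of particles of speed $j$, in a system where particles may slow down or disappear but never accelerate. We need to bound the mass that passes a well-chosen barrier. By (D), a moving particle must lie over stationary ones whenever $\omega>0$, and near the barrier these are scarce. Lemma \ref{flux} makes this quantitative, and one application of it already gives \eqref{conj}. To go further, we observe that the vacancies, seen from a particle of speed $2$, obey the same rules, and we apply the lemma again.

Several ideas come from earlier work. Limits of multi-parameter branching functions, with their monotonicity, Lipschitz continuity and submodularity, were used for point--line pairs by Cohen, Pohoata and Zakharov \cite{CPZ}. Applying a planar estimate on short ranges of scales is a familiar device; see for instance \cite{KWZ,OPY}. The two cases of (D) are analogous to the two-stage passage from points to tangent rectangles to circles in \cite{X}. Lemma \ref{flux} is modelled on addition theorems for Schnirelmann density, such as Mann's \cite{M}.

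We do not determine the sharp bound for $5s/3<t<3-7s/3$. We expect that $16s/9$ can be replaced by $2s$ in \eqref{bound}, but have not proved this. The remaining terms cannot be improved.

\begin{example}\label{ex}
Let $t\le2$. As in \cite{Liu}, take a linear $(s,t)$-Furstenberg set of dimension \eqref{linear}, choose the origin so that a $t$-dimensional family of its lines avoids it, and invert in the unit circle. The result is a circular $(s,t)$-Furstenberg set of the same dimension. Also, if $A\subset[0,1]$ has dimension $s$, then $A\times\R$ is a circular $(s,3)$-Furstenberg set of dimension $1+s$.
\end{example}

Section 2 collects notation and tools. Theorems \ref{geo} and \ref{real} are proved in Sections 3 and 4, and Lemma \ref{flux} in Section 5.

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of the scale, and $x_+=\max\{x,0\}$. Hausdorff content is denoted by $\mathcal H^q_\infty$ and cardinality by $\#$. For vectors, $\le$, $\vee$ (maximum) and $\wedge$ (minimum) are taken coordinatewise. For a function $m\ge0$, $\spt m$ is the support of the measure $m(a)\,da$.

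A bounded set $\mathcal F\subset C^3[0,1]$ will be called \emph{cinematic} if, for some $C$,
\begin{equation}\label{cin}
\|f-g\|_{C^3}\le C\sum_{j=0}^2|(f-g)^{(j)}(x)|\qquad\text{for all }f,g\in\mathcal F,\ x\in[0,1].
\end{equation}
We identify $\mathcal F$ with a subset of $\R^3$ through the bi-Lipschitz map $f\mapsto(f(0),f'(0),f''(0))$.

\begin{rem}\label{graphs}
Let $F$ be a circular $(s,t)$-Furstenberg set, $0<s'<s$ and $0<t'<t$. After an affine change of coordinates, there is a cinematic family $\mathcal F$ with
\begin{equation}\label{graphF}
\dimH\mathcal F>t',\qquad \dimH\{x\in[0,1]:(x,f(x))\in F\}>s'\quad\text{for all }f\in\mathcal F.
\end{equation}
Indeed, for each $z\in K$ we can choose a rotation by a multiple of $\pi/2$, a closed rational interval $I$ and a closed rational ball $Z\ni z$ with two properties. First, in the rotated coordinates the upper half of each circle in $Z$ is a smooth graph over a neighbourhood of $I$. Second, the upper arc of $S(z)$ over $I$ meets $F$ in dimension greater than $s'$. By countable stability, one choice works for a set of $z$ of dimension greater than $t'$. The graphs depend smoothly on $z\in Z$. Conversely, the formula for the osculating circle expresses $z$ as a smooth function of $(x,f(x),f'(x),f''(x))$ on the region $f''<0$. This gives \eqref{cin} once $I$ is rescaled to $[0,1]$.

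Only \eqref{graphF} is used below. Hence Theorem \ref{main} holds for every smooth family of graphs $f_z$, $z\in\R^3$, with $\det\partial_z(f_z,f_z',f_z'')\neq0$. This includes the sine waves of \cite{GHORT}.
\end{rem}

\begin{defn}
A non-empty finite $\delta$-separated set $P\subset\R^n$ is a \emph{$(\delta,q,C)$-set} if $\#(P\cap B(x,r))\le Cr^q\#P$ for all $x\in\R^n$ and $r\ge\delta$.
\end{defn}

\begin{lem}[{\cite[Lemma 3.13]{FO}}]\label{frost}
If $Q\subset\R^n$ is bounded, $\mathcal H^q_\infty(Q)=\beta>0$ and $0<\delta<1$, then $Q$ contains a $\delta$-separated set $P$ with $\#P\gtrsim\beta\delta^{-q}$ and $\#(P\cap B(x,r))\lesssim(r/\delta)^q$ for all $x$ and $r\ge\delta$.
\end{lem}

In particular, let $q\le n$ and suppose that $Q$ carries a probability measure with $\mu(B(x,r))\le Cr^q$ for $r\ge\delta$. Then $Q$ contains a $(\delta,q,O(C))$-set, as one sees by applying the lemma to the $\delta$-neighbourhood of $Q$.

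Our only deep input is the Ren--Wang theorem, which we state after point--line duality.

\begin{thm}[{\cite[Theorem 4.1]{RW}}]\label{RW}
Given $0<p\le1$, $0<q\le2$, $C\ge1$ and $\varepsilon>0$, there is $\eta>0$ such that the following holds for all small $\Delta>0$. Let $\mathcal L\subset[-C,C]^2$ be a $(\Delta,q,\Delta^{-\eta})$-set, and for each $\ell=(\ell_0,\ell_1)\in\mathcal L$ let $A_\ell\subset[0,1]$ be a $(\Delta,p,\Delta^{-\eta})$-set. Then at least
$$\Delta^{\varepsilon-p-\min\{q,(p+q)/2,1\}}$$
discs of radius $\Delta$ are needed to cover $\{(X,\ell_0+\ell_1X):\ell\in\mathcal L,\ X\in A_\ell\}$.
\end{thm}

We turn to the tool needed for Theorem \ref{real}. Let $s>0$, and let $\omega\colon[0,1]\to[0,1]$ be measurable. Put $E=\spt\omega$ and $G(a)=\int_0^a\omega$, and assume that
\begin{equation}\label{clock}
\omega>0\text{ a.e.\ on }E,\qquad G(a)\ge sa\quad\text{for }0\le a\le1.
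\end{equation}
In particular $0\in E$.

\begin{defn}
A \emph{path} is a function
$$y(a)=(T-a)+(\tau-a)_+,\qquad 0\le a\le T,$$
where $0<T\le1$ and $0\le\tau\le T$. It moves with speed $2$ until time $\tau$, then with speed $1$, and reaches $0$ at time $T$. The path is \emph{fast} if $E\cap(\tau,T]=\emptyset$, and \emph{slow} otherwise. We put $\theta=T$ for slow paths and $\theta=(T+\tau)/2=y(0)/2$ for fast paths. A measure $\nu$ on paths has \emph{occupation densities} $n_1,n_2$ if, for all Borel $\varphi\ge0$,
$$\int\!\!\int_{\{a:\,y'(a)=-i\}}\varphi(a,y(a))\,da\,d\nu=\iint\varphi\, n_i\,da\,dy,\qquad i=1,2.$$
\end{defn}

\begin{lem}\label{flux}
Assume \eqref{clock}. Let $0<\sigma<1$, and let $D\ge0$ satisfy $\int_0^yD\le\sigma y$ for $0\le y\le Y$. Let $\nu$ be a finite measure on paths with $y(0)\le Y$, with occupation densities $n_1,n_2\le1$. Suppose that, for $i=1,2$,
\begin{equation}\label{support}
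D(y)\ge\min\{1,n_i(a,y)+\omega(a)\}\quad\text{for a.e.\ $(a,y)$ with $a\in E$ and $n_i(a,y)>0$.}
\end{equation}
Then the distributions of $\theta$ over the slow and the fast paths have densities, which we denote by $m_1$ and $2m_2$ respectively. For $i=1,2$ we have $m_i+\omega\le1$ a.e., and
\begin{equation}\label{flux1}
\int_p^q m_i+G(q)-G(p)\le\sigma(q-p)\qquad\text{for }p\in E,\ q\in\spt m_i,\ p\le q.
\end{equation}
If $\nu\ne0$, then $\sigma\ge s$. Whenever $\sigma\ge s$,
\begin{equation}\label{flux2}
\int_p^q m_i\le\sigma(q-p)+G(p)-sq\qquad\text{for }p\in E,\ p\le q\le1.
\end{equation}
\end{lem}

The proof is elementary and is given in Section 5.

\section{Proof of Theorem \ref{geo}}

By Remark \ref{graphs} we may assume \eqref{graphF}. In this section we write $s,t$ for $s',t'$. There are four steps. Step 1 discretises the problem. Step 2 constructs a submodular function $\Phi$ and proves (A). Step 3 differentiates $\Phi$ and proves (B) and (C). Step 4 proves (D).

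\step1 By \eqref{graphF} there is $c>0$ such that the family of $f\in\mathcal F$ with $\mathcal H^s_\infty\{x:(x,f(x))\in F\}>c$ has $\mathcal H^t_\infty$-content greater than $c$. Take any $k_0$ with $\sum_{k\ge k_0}k^{-2}<c$. Cover $F$ by dyadic squares of side at most $2^{-k_0}$ with $\sum(\text{side})^\alpha\le1$, and let $F_k$ be the union of those of side $2^{-k}$. Using subadditivity twice, we find $k\ge k_0$ with
$$\mathcal H^t_\infty\big\{f:\ \mathcal H^s_\infty\{x:(x,f(x))\in F_k\}\ge k^{-2}\big\}\ge k^{-2}.$$
Put $\delta=2^{-k}$. Apply Lemma \ref{frost} to this family, and then to the set of $x$ belonging to each selected $f$. Along a sequence $\delta\to0$ we obtain finite sets $\Omega_0\subset\mathcal F\times[0,1]$ such that:
\begin{itemize}
\item[(a)] $\#\Omega_0=\delta^{-s-t+o(1)}$, and $O(\delta^{-t})$ functions occur in $\Omega_0$;
\item[(b)] for $r,r'\ge\delta$, at most $O((r/\delta)^t(r'/\delta)^s)$ pairs $(f,x)\in\Omega_0$ have $f$ in a given $r$-ball and $x$ in a given $r'$-ball;
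\item[(c)] the points $(x,f(x))$ with $(f,x)\in\Omega_0$ lie in at most $\delta^{-\alpha}$ squares of side $\delta$.
\end{itemize}

Consider the cone
$$\mathcal C=\{u=(a,b_0,b_1,b_2)\in\R^4:\ 0\le b_0-b_1\le a,\ \ 0\le b_1-b_2\le a\},$$
which is closed under $\vee$. We index the coordinates by $*,0,1,2$ and write $\e_*,\e_0,\e_1,\e_2$ for the standard basis. For $u\in\mathcal C$, call a subset of $\mathcal F\times[0,1]$ \emph{$u$-small} if any two of its elements $(f,x),(g,x')$ satisfy
\begin{equation}\label{small}
|x-x'|\lesssim\delta^a,\qquad |(f-g)^{(j)}(x)|\lesssim\delta^{b_j}\quad(j=0,1,2).
\end{equation}
By \eqref{cin}, these bounds give $\|f-g\|_{C^3}\lesssim\delta^{b_2}$. Since $b_1\le a+b_2$ and $b_0\le a+b_1$, integration shows that the bounds on $(f-g)^{(j)}$ then hold at every point within $O(\delta^a)$ of $x$.

Put $x_a=\delta^a\lfloor\delta^{-a}x\rfloor$. The \emph{$u$-cells} are the level sets of
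$$(f,x)\longmapsto\big(x_a,\ \lfloor\delta^{-b_0}f(x_a)\rfloor,\ \lfloor\delta^{-b_1}f'(x_a)\rfloor,\ \lfloor\delta^{-b_2}f''(x_a)\rfloor\big).$$
By the preceding observation, $u$-cells are $u$-small, and for $u\le u'$ in $\mathcal C$,
\begin{equation}\label{trivial}
\text{every $u$-small set meets $O(\delta^{-\|u'-u\|_1})$ of the $u'$-cells.}
\end{equation}
Also, $u'$-small sets are $u$-small.

We now make the cells uniform. Take the first $m$ points $u^1,\dots,u^m$ in an enumeration of $\mathcal C\cap\mathbb Q^4$. By pigeonholing, there are $M_1,\dots,M_m$ and a set of at least $\#\Omega_0/\Lambda$ elements, with $\Lambda=(C\log(1/\delta))^m$, whose $u^j$-cells contain between $M_j$ and $2M_j$ elements of $\Omega_0$ for every $j$. Starting from this set, repeatedly empty any $u^j$-cell that has fewer than $M_j/(2m\Lambda)$ remaining elements. At most $\#\Omega_0/M_j$ of the $u^j$-cells are involved, so at most $\#\Omega_0/(2\Lambda)$ elements are removed in total. Let $m\to\infty$ slowly as $\delta\to0$. We obtain $\Omega\subset\Omega_0$ with $\#\Omega=\delta^{-s-t+o(1)}$ such that, for each rational $u\in\mathcal C$, all $u$-cells meeting $\Omega$ contain the same number of its elements up to a factor $\delta^{o(1)}$.

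\step2 Let $N(u)$ be the number of $u$-cells meeting $\Omega$. By \eqref{trivial} and a diagonal argument, the limit
$$\Phi(u)=\lim\frac{\log N(u)}{\log(1/\delta)}$$
exists along a subsequence for all $u\in\mathcal C$. It is non-decreasing, and comparison with $u\vee u'$ gives $|\Phi(u)-\Phi(u')|\le\|u-u'\|_1$. If $u\le u'$ lie in $\mathcal C$ and $Q\subset\Omega$ is $u$-small, then
\begin{gather}
\#Q\le\delta^{\Phi(u)-o(1)}\#\Omega,\label{mass}\\
Q\text{ meets at most }\delta^{\Phi(u)-\Phi(u')-o(1)}\text{ of the $u'$-cells}.\label{cover}
\end{gather}
Here $o(1)$ depends only on $u,u'$ and the constants in \eqref{small}. For rational $u$, \eqref{mass} follows from uniformity. For rational $u'$, \eqref{cover} follows from uniformity and \eqref{mass}, because the union of the $u'$-cells meeting $Q$ is $u$-small. The general cases follow from \eqref{trivial} by rational approximation from above.

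Suppose that $u,u',u\wedge u'\in\mathcal C$. A $u$-cell is $(u\wedge u')$-small, and its intersection with a $u'$-cell is $(u\vee u')$-small. So \eqref{cover} gives $N(u\vee u')\le N(u)\delta^{\Phi(u\wedge u')-\Phi(u')-o(1)}$, that is,
\begin{equation}\label{submod}
\Phi(u\vee u')+\Phi(u\wedge u')\le\Phi(u)+\Phi(u').
\end{equation}
Define
$$w(a,b)=(a,b,b-a,b-2a),\qquad\psi=\Phi\circ w,\qquad\omega(a)=\frac d{da}\Phi(a,1,1,1).$$
By (a) and (b), $\Phi(a,b,b,b)\ge sa+tb$ for $a,b\in[0,1]$, and $\Phi(0,1,1,1)\le t$. Since $\mathcal F$ is bounded, $\Phi(0,b,b,b)=0$ for $b\le0$. For the same reason, the pairs with $(x,f(x))$ in a given $\delta$-square form a $w(1,1)$-small set, so (c) gives $\psi(1,1)\le\alpha$. This proves (A).

\step3 The points $w(z)$, $z=(a,b)$, lie on the boundary of $\mathcal C$, so differentiating $\Phi$ there needs an argument. For $a>0$, the tangent cone of $\mathcal C$ at $w(z)$ is
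$$\mathcal T=\{v\in\R^4:\ v_0-v_1\le v_*,\ \ v_1-v_2\le v_*\}.$$
We claim that there are a measurable $d=(d_*,d_0,d_1,d_2)$ with values in $[0,1]^4$ and a sequence $\lambda\to0$ such that, for almost every $z$,
\begin{equation}\label{diff}
\Phi(w(z)+\lambda v)=\Phi(w(z))+\lambda\, d(z)\cdot v+o(\lambda)\quad\text{locally uniformly in }v\in\mathcal T.
\end{equation}

For $\varphi\in C_c^\infty(\{a>0\})$, set
$$\Phi_\varphi(v)=\int\Phi(w(z)+v)\varphi(z)\,dz,\qquad v\in U:=\operatorname{int}\mathcal T\cap B(0,r),$$
where $r$ is small in terms of $\varphi$. Suppose $\varphi\ge0$, and let $H$ be the distributional Hessian of $\Phi_\varphi$ on $U$. By \eqref{submod}, $H_{ij}$ is a non-positive measure for $i\ne j$. Since $w$ is linear, integration by parts gives
\begin{equation}\label{Hw}
Hw(\zeta)=-\nabla\Phi_{\partial_\zeta\varphi}\in L^\infty(U)\qquad\text{for }\zeta\in\R^2.
\end{equation}
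Take $\pi=w(1,3)=(1,3,2,1)$ and $\pi'=w(0,1)=(0,1,1,1)$. The four ratios $r_i=\pi_i'/\pi_i$ are distinct, and
$$\sum_{i,j}H_{ij}\pi_i\pi_j(r_i-r_j)^2=2\sum_ir_i^2\pi_i(H\pi)_i-2\,\pi'\cdot H\pi'\in L^\infty(U).$$
All terms on the left have the same sign, so $H_{ij}\in L^\infty$ for $i\neq j$. As $H\pi\in L^\infty$, the diagonal entries are bounded too. Hence $\nabla\Phi_\varphi$ is Lipschitz on the convex set $U$ and has a limit at $0$. By linearity this holds for every test function $\varphi$. For $\varphi\ge0$ we have $0\le\partial_i\Phi_\varphi\le\int\varphi$, so there are functions $0\le d_i\le1$ with
\begin{equation}\label{weak}
\lim_{v\to0}\partial_i\Phi_\varphi(v)=\int d_i\varphi.
\end{equation}

We can now prove (C). Since $w(1,j)=(1,j,j-1,j-2)$ and $H$ is symmetric, for $\varphi\ge0$ we have
$$\sum_{j=k}^2\big(Hw(1,j)\big)_j=\sum_{j=k}^2H_{*j}+\sum_{0\le l<k\le j\le2}(j-l)H_{lj}\le0.$$
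By \eqref{Hw} and \eqref{weak}, this yields $\sum_{j\ge k}\int d_j(\partial_a+j\partial_b)\varphi\ge0$, which is (C).

To prove \eqref{diff}, fix an index $i$, a number $c>0$ and a vector $v$ with $v,v+c\e_i\in\operatorname{int}\mathcal T$. Put
$$R_\lambda(z)=\frac{\Phi(w(z)+\lambda v+\lambda c\e_i)-\Phi(w(z)+\lambda v)}{\lambda c}.$$
Fix $\varphi\ge0$. By \eqref{weak}, $\int R_\lambda\varphi\to\int d_i\varphi$. Consider small vectors $\mathbf n\in\operatorname{int}\mathcal T$ whose $i$-th coordinate is zero and whose other coordinates are positive. They exist: for $i=*,0,1,2$ take small multiples of $(0,1,2,3)$, $(3,0,1,1)$, $(3,1,0,1)$, $(3,1,1,0)$ respectively. For small $\lambda$, \eqref{submod} gives
$$R_\lambda(z)\ge\frac{\Phi(w(z)+\mathbf n+\lambda(v_i+c)\e_i)-\Phi(w(z)+\mathbf n+\lambda v_i\e_i)}{\lambda c}.$$
The range of $w$ and the hyperplane $\e_i^\perp$ span $\R^4$. So, by the theorems of Rademacher and Fubini, for almost every such $\mathbf n$ the right side tends to $\partial_i\Phi(w(z)+\mathbf n)$ for almost every $z\in\spt\varphi$. Therefore $\int\varphi\liminf_\lambda R_\lambda\ge\partial_i\Phi_\varphi(\mathbf n)$. Letting $\mathbf n\to0$ and varying $\varphi$, we get $\liminf_\lambda R_\lambda\ge d_i$ almost everywhere. Consequently
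$$\int|R_\lambda-d_i|\varphi=\int(R_\lambda-d_i)\varphi+2\int(d_i-R_\lambda)_+\varphi\longrightarrow0.$$
Choose one sequence $\lambda\to0$ along which $R_\lambda\to d_i$ almost everywhere, for all $i$ and all rational $v,c$. Any two rational points of $\operatorname{int}\mathcal T$ are joined in $\operatorname{int}\mathcal T$ by an axis-parallel polygonal line with rational vertices. As $\Phi$ is Lipschitz, \eqref{diff} follows. Taking $v=w(0,1)$ and $v=w(1,0)$ gives (B).

\step4 For $(a,b)\in(0,1)^2$, apply \eqref{submod} to $w(a,b)+\lambda\e_*$ and $(a,1,1,1)$. This gives $d_*\ge\omega(a)$ almost everywhere. It remains to show that, if \eqref{diff} holds at $z=(a,b)$ and $i\in\{0,1\}$, then
\begin{equation}\label{local}
d_*>0\ \text{ and }\ d_{i+1}>0\quad\Longrightarrow\quad d_i\ge\min\{1,d_{i+1}+d_*\}.
\end{equation}

Put $p=d_*$ and $q=d_i+d_{i+1}$. Fix $\varepsilon>0$ and then a small $\eta>0$. Fix $\lambda<a$ such that the error in \eqref{diff} is at most $\eta\lambda/4$ for $|v|\le2$. Set
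$$\Delta=\delta^\lambda,\qquad u=w(z)+(1-i)\lambda\e_2,\qquad\mathbf l=\e_i+\e_{i+1}.$$
For $0\le r\le1$, the points $u+\lambda r\mathbf l$, $u+\lambda(\mathbf l+r\e_*)$ and $u+\lambda(\e_*+\e_i)$ belong to $\mathcal C$.

Let $Q$ be the largest intersection of $\Omega$ with a $u$-cell, so that $\#Q\ge\delta^{\Phi(u)+o(1)}\#\Omega$. Let $\mu$ be the uniform probability measure on $Q$, let $x_0$ be the common value of $x_a$ on $Q$, and fix a function $f_0$ occurring in $Q$. For $(f,x)\in Q$, put
$$X=\delta^{-a}(x-x_0),\qquad h_f(X)=\delta^{ia-b}(f-f_0)^{(i)}(x_0+\delta^aX),\qquad\ell(f)=(h_f(0),h_f'(0)).$$
Then $|\ell(f)|\lesssim1$. Since $\|f-f_0\|_{C^3}\lesssim\delta^{b-2a+(1-i)\lambda}$, we have $|h_f''|\lesssim\delta^{ia+(1-i)\lambda}\le\Delta$. Thus
\begin{equation}\label{affine}
h_f(X)=h_f(0)+h_f'(0)X+O(\Delta).
\end{equation}

Confining $\ell(f)$ to a disc of radius $\Delta^r$ defines a $(u+\lambda r\mathbf l)$-small subset of $Q$. Confining $\ell(f)$ to a $\Delta$-square and $X$ to an interval of radius $\Delta^r$ defines a $(u+\lambda(\mathbf l+r\e_*))$-small subset. Apply \eqref{mass} and \eqref{diff} for $r$ in a finite $\eta/10$-net of $[0,1]$. For small $\delta$ and all $\rho\in[\Delta,1]$, we get
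\begin{equation}\label{frostman}
\mu\{\ell(f)\in B\}\le\Delta^{-\eta}\rho^q,\qquad\mu\{\ell(f)\in R,\ X\in J\}\le\Delta^{q-\eta}\rho^p.
\end{equation}
Here $B$ is any disc and $J$ any interval of radius $\rho$, and $R$ is any square of the $\Delta$-grid. Next apply \eqref{cover} with $u'=u+\lambda\mathbf l$ and with $u'=u+\lambda(\e_*+\e_i)$. It shows that the points $\ell(f)$ meet at most $\Delta^{-q-\eta}$ grid squares, and that the points $(X,h_f(X))$ meet at most $\Delta^{-p-d_i-\eta}$ grid squares.

The squares $R$ with $\mu\{\ell(f)\in R\}\ge\frac12\Delta^{q+\eta}$ therefore carry at least half of the mass. By \eqref{frostman} and the comment after Lemma \ref{frost}, their centres contain a $(\Delta,q,\Delta^{-3\eta})$-set. Likewise, for each such $R$, the values of $X$ occurring with $\ell(f)\in R$ contain a $(\Delta,p,\Delta^{-3\eta})$-set. If $\eta$ is small enough, Theorem \ref{RW} and \eqref{affine} give
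$$p+d_i+\eta\ge p+\min\{q,(p+q)/2,1\}-\varepsilon.$$
Let $\eta\to0$ and then $\varepsilon\to0$. Since $d_i<q$, either $d_i\ge1$ or $2d_i\ge p+q$. This proves \eqref{local} and the theorem.\qed

\section{Proof of Theorem \ref{real}}

We may assume \eqref{clock}. To see this, choose compact sets $K_j\subset\{\omega>0\}\cap[2^{-j-1},2^{-j}]$, $j\ge0$, that omit measure at most $\eta2^{-j-2}$. Restrict $\omega$ to the compact set $\{0\}\cup\bigcup_jK_j$. The result is an $(s-\eta,t,\alpha)$-profile satisfying \eqref{clock} with $s-\eta$ in place of $s$, and we can let $\eta\to0$ at the end.

We may also assume $\alpha<1+s$. Fix $\sigma$ with $(\alpha-s)_+<\sigma<1$. We will prove that
\begin{equation}\label{goal}
t\le\sigma+(\sigma-s)_++\Big(\sigma-\frac{4s}3\Big)_+=\max\Big\{\sigma,\ 2\sigma-s,\ 3\sigma-\frac{7s}3\Big\}.
\end{equation}
This says that $\sigma\ge\min\{t,(s+t)/2,t/3+7s/9\}$, and the theorem follows on letting $\sigma\downarrow(\alpha-s)_+$.

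Step 1 represents the densities by trajectories. Step 2 chooses a barrier and reduces \eqref{goal} to a bound for the fast paths. Step 3 applies Lemma \ref{flux} to the vacancies, and Step 4 completes the count.

\step1 Set
$$(\rho_1,\dots,\rho_6)=(d_2,d_1,d_0,1-d_0,1-d_1,1-d_2),\qquad(v_1,\dots,v_6)=(2,1,0,0,1,2).$$
By (C), the distributions
$$J_k=-\sum_{j\le k}(\partial_a+v_j\partial_b)\rho_j$$
are non-negative: indeed $J_4=J_2$, $J_5=J_1$ and $J_0=J_6=0$.

A \emph{trajectory} is given by a starting point $\gamma(0)\in\R$ and times $0=\tau_0\le\tau_1\le\dots\le\tau_6=1$. During $(\tau_{k-1},\tau_k)$ it is in \emph{phase $k$}, and its position $\gamma(a)$, a continuous function, increases with speed $v_k$. Phases 1--3 represent particles and phases 4--6 vacancies. We claim that there is a Radon measure $\Pi$ on trajectories with
\begin{equation}\label{super}
\int\!\!\int_{\tau_{k-1}}^{\tau_k}\varphi(a,\gamma(a))\,da\,d\Pi=\int_0^1\!\!\int_\R\varphi\rho_k\,db\,da\qquad(1\le k\le6)
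\end{equation}
for all Borel $\varphi\ge0$.

The proof follows that of the superposition principle \cite[Section 8.2]{AGS}. Convolve each $\rho_k$ with a mollifier of width $\eta$ supported in $\{a<0\}$, and add the constant $\eta$. This gives smooth functions $\rho_k^\eta\ge\eta$ on $[0,1]\times\R$, whose associated $J_k^\eta$ are smooth, bounded and non-negative. Run the Markov process with initial densities $\rho_k^\eta(0,\cdot)$ that moves with speed $v_k$ in phase $k$ and passes to phase $k+1$ at rate $J_k^\eta/\rho_k^\eta$. Its densities $\tilde\rho_k$ solve
$$(\partial_a+v_k\partial_b)\tilde\rho_k=\frac{J^\eta_{k-1}}{\rho^\eta_{k-1}}\tilde\rho_{k-1}-\frac{J^\eta_k}{\rho^\eta_k}\tilde\rho_k,$$
where the first term on the right is absent for $k=1$. This triangular system has a unique solution, so $\tilde\rho_k=\rho_k^\eta$. The starting point has density $3+6\eta$ and the switching times range over a compact set. Hence the resulting measures have a vague subsequential limit $\Pi$ as $\eta\to0$. For $\varphi\in C_c$, the inner integral on the left of \eqref{super} is a continuous, compactly supported function of the trajectory. The claim follows.

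Fubini's theorem and the substitution $c=\gamma(a)-\kappa a$ in \eqref{super} give the following \emph{crossing formula}. Fix $\kappa\ne v_k$. For almost every $c$, the times at which trajectories in phase $k$ meet the line $b=c+\kappa a$ have distribution
\begin{equation}\label{cross}
|v_k-\kappa|\,\rho_k(a,c+\kappa a)\,da.
\end{equation}

\step2 Call a trajectory \emph{full} if $\tau_3>0$, and \emph{empty} otherwise. By \eqref{super} and (B), for almost every $a$ the distribution of $\gamma(a)$ on $\{\tau_3>a\}$ is $\partial_b\psi(a,b)\,db$. Letting $a\to0$, we find
$$\Pi\{\text{full},\ \gamma(0)<b\}=\psi(0,b).$$
For a full trajectory let $\xi=\gamma(\tau_2)$ be its last position as a particle, and put
$$\Sigma(b)=\Pi\{\text{full},\ \xi<b\}.$$
A trajectory that passes the position $b$ in phase 1 or 2 is full and has $\gamma(0)<b<\xi$. So, for almost every $b\in(0,1)$, \eqref{cross}, (B), (D) and (A) give
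$$\Sigma(b)\le\psi(0,b)-\int_0^1(2d_2+d_1)\,da=\psi(1,b)-\int_0^1d_*\,da\le\alpha-s.$$
The function $\Sigma$ is non-decreasing and left-continuous, with $\Sigma(0)=0$ and $\Sigma(1)<\sigma$. Hence $\Sigma(b)-\sigma b$ attains its minimum over $[0,1]$ at some $L>0$, and
\begin{equation}\label{KT}
\Sigma(L)-\Sigma(L-y)\le\sigma y\qquad\text{for }0\le y\le L.
\end{equation}

Each full trajectory with $\gamma(0)<L\le\xi$ defines a path $y=L-\gamma$, stopped at the first time $T$ with $\gamma(T)=L$. Here $\tau=\min\{\tau_1,T\}$. Let $\nu$ be the resulting measure on paths. By (A) and \eqref{KT}, its total mass is
$$\psi(0,L)-\Sigma(L)\ge(t-\sigma)L.$$
Almost all of these paths have $y(0)\le L$, and $n_i(a,y)\le d_i(a,L-y)$.

Let $D(y)=\Sigma'(L-y)$. By \eqref{KT}, $\int_0^yD\le\sigma y$ for $y\le L$. A trajectory in phase 3 is full and sits at $\xi$, so $d_0(a,L-y)\le D(y)$ almost everywhere. For $a\in E$, condition (D) shows that $d_0\ge\min\{1,d_i+\omega\}$ almost everywhere on $\{d_i>0\}$, for both $i=1$ and $i=2$. Thus \eqref{support} holds, and Lemma \ref{flux} applies with $Y=L$. It provides $m_1$ and $m_2$, supported in $[0,L]$ and $[0,L/2]$ respectively, with
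$$(t-\sigma)L\le\int m_1+2\int m_2,\qquad\int m_1\le(\sigma-s)_+L.$$
To prove \eqref{goal}, it now suffices to show that
\begin{equation}\label{fastgoal}
0<\chi<\frac2L\int m_2\quad\Longrightarrow\quad\sigma-\chi\ge\frac{4s}3.
\end{equation}
Fix such a $\chi$. Then $\chi<1$ because $m_2\le1$, and $\sigma\ge s$ because $\nu\ne0$.

\step3 The Lipschitz function $W(a)=\int_0^am_2-\chi a$ satisfies $W(0)=0<W(L/2)$. Consider the times at which $W$ first reaches the levels in $(0,W(L/2))$. They form a set of positive measure, since $W$ maps null sets to null sets. We may therefore choose one of them, $h\in(0,L/2)$, such that \eqref{cross} holds for the line
$$b=\ell(a):=L-2h+2a$$
and the phases $2,3,4,5$. This line reaches the barrier $L$ at time $h$. Since $W(a)\le W(h)$ for $a\le h$, and $\omega\le1-m_2$,
\begin{equation}\label{hchoice}
G(h)-G(a)\le\int_a^h(1-m_2)\le(1-\chi)(h-a)\qquad\text{for }0\le a\le h.
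\end{equation}
In particular $1-\chi\ge s$.

Each empty trajectory that meets $\ell$ in phase 4 or 5, at a time $T\in(0,h)$, defines a path $y=\gamma-\ell$ with $\tau=\min\{\tau_4,T\}$. Let $\nu^*$ be the resulting measure on paths. Its occupation densities vanish unless $0<y<2(h-a)$, and
$$n_1^*(a,y)\le1-d_1(a,\ell(a)+y),\qquad n_2^*(a,y)\le1-d_0(a,\ell(a)+y).$$
We check that Lemma \ref{flux} applies to $\nu^*$ with $Y=2h$, with $1-\chi$ in place of $\sigma$, and with
$$D^*(y)=1-m_2(h-y/2).$$
The bound $\int_0^yD^*\le(1-\chi)y$ is contained in \eqref{hchoice}.

For \eqref{support}, consider a trajectory that gave a fast path in Step 2. It starts at $L-2\theta$. By the definition of a fast path, every $a\in E$ with $a<\theta$ satisfies $a\le\tau_1$. Since $\theta$ has density $2m_2$, \eqref{super} gives
$$d_2(a,L-2\theta+2a)\ge m_2(\theta)\qquad\text{for a.e.\ $(a,\theta)$ with $a\in E$, $a<\theta$.}$$
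Taking $\theta=h-y/2$, we obtain $D^*(y)\ge1-d_2(a,\ell(a)+y)$ for almost every $(a,y)$ with $a\in E$ and $0<y<2(h-a)$. On the other hand, for $a\in E$, (D) implies that $d_{j+1}\le(d_j-\omega)_+$ whenever $d_j<1$. Hence, for $j=0,1$,
$$1-d_j>0\quad\Longrightarrow\quad1-d_2\ge\min\{1,1-d_j+\omega\}.$$
This proves \eqref{support} for $\nu^*$ and $D^*$.

Let $m_1^*,m_2^*$ be given by the lemma. Both are supported in $[0,h]$, and
\begin{equation}\label{dual}
\int_0^Bm_1^*\le(1-\chi-s)B\quad(0\le B\le h),\qquad\int_0^hm_2^*\le(1-\chi)h-G(h).
\end{equation}
The first bound is \eqref{flux2} with $p=0$. For the second, let $q=\max(\{0\}\cup\spt m_2^*)$, and add \eqref{flux1} on $[0,q]$ to \eqref{hchoice} with $a=q$.

\step4 Let $p$ be the least element of $(E\cap[h,2h])\cup\{2h\}$, and put $B=2h-p$. Then
\begin{equation}\label{pB}
0\le B\le h,\qquad G(h)=G(p)\ge sp.
\end{equation}
Let $\mathcal A$ be the set of trajectories that meet $\ell$ either with speed $0$ at a time in $(0,h)$, or with speed $1$ at a time in $(0,B)$. The two alternatives are exclusive, because $\gamma-\ell$ is non-increasing. Since $\rho_3+\rho_4=\rho_2+\rho_5=1$, the crossing formula gives
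$$\Pi(\mathcal A)=2h+B.$$
We divide $\mathcal A$ into three parts.

\emph{Empty trajectories.} Each gives a path of $\nu^*$. If it meets $\ell$ with speed $0$, then $\tau=T$ and the path is fast. Thus each such path is either fast, or slow with $T<B$. By \eqref{dual}, this part has measure at most
$$2(1-\chi)h-2G(h)+(1-\chi-s)B.$$

\emph{Full trajectories with $\xi<L$.} These have $\xi\ge\gamma(0)>L-2h$. By \eqref{KT}, their measure is at most $2\sigma h$.

\emph{Full trajectories with $\xi\ge L$.} Such a trajectory meets $\ell$ at a position below $L\le\xi$. It therefore does so in phase 2, at a time $a<B$. It keeps speed $1$ until it reaches $L$, at time $T=2h-a\in(p,2h)$. If $B>0$, then $p\in E$ and $\tau_1<a<p<T$, so its path in Step 2 is slow. By \eqref{flux2} and \eqref{pB}, this part has measure at most
$$\int_p^{2h}m_1\le\sigma B+G(h)-2sh.$$
If $B=0$, this part is empty and the right side is non-negative by \eqref{pB}.

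Adding the three bounds and cancelling $2h+B$, we obtain
$$(\sigma-\chi)(2h+B)\ge G(h)+sB+2sh\ge sp+sB+2sh=4sh.$$
Since $2h+B\le3h$, this proves \eqref{fastgoal}, and hence the theorem.\qed

\section{Proof of Lemma \ref{flux}}

The idea is to cut $[p,q]$ into intervals in which the times of $E$ come first and the arrival times come afterwards. On each interval, the arriving mass and the earlier motion of a single path use disjoint parts of $\int D$. Lemma \ref{dens} treats the arriving mass, and Lemma \ref{block} adds the single path.

Extend $D$ by zero beyond $Y$, and put $\mathcal D(y)=\int_0^yD\le\sigma y$. A \emph{gap} is a component of $[0,1]\setminus E$. Say that slow paths have \emph{class $1$} and fast paths have \emph{class $2$}. For a path of class $i$, let $T'=\max(E\cap[0,T])$, which is positive by \eqref{clock}. If $T\in E$, then $\theta=T=T'$. Otherwise $\theta$ lies in the same gap as $T$, and $T'$ is the left endpoint of that gap. In both cases,
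\begin{equation}\label{before}
\text{the path has speed $i$ immediately before $T'$, and }\ y(T')=i(\theta-T').
\end{equation}

\begin{lem}\label{dens}
The distribution of $\theta$ over class $i$ has a density $im_i$. Almost everywhere on $E$ we have $m_i\le(\sigma-\omega)_+$. Almost everywhere on a gap with left endpoint $c$ we have $m_i(a)\le\min\{1,D(i(a-c))\}$.
\end{lem}

\begin{proof}
For almost every $y>0$, the times at which paths pass the level $y$ with speed $i$ have density $in_i(\cdot,y)$, and \eqref{support} holds for almost every $a$. Since $\mathcal D(y)\le\sigma y$, there are such levels $y_k\downarrow0$ with $D(y_k)\le\sigma<1$. Then $n_i(\cdot,y_k)\le M$, where $M=(\sigma-\omega)_+$ on $E$ and $M=1$ off $E$. A path with final speed $i$ passes $y_k$ at time $T-y_k/i$ for all large $k$. By Fatou's lemma, applied to non-negative continuous test functions, the distribution of $T$ over these paths is at most $iM\,da$. By \eqref{before}, this proves the assertion on $E$.

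Now let $c$ be the left endpoint of a gap. Since $c\in\spt\omega$, there are times $a_k\uparrow c$ in $E$ at which the positions of the paths of speed $i$ have density $n_i(a_k,\cdot)\le\min\{1,D\}$. Consider the paths of class $i$ with $\theta$ in this gap. By \eqref{before} and Fatou's lemma, the distribution of $y(c)=i(\theta-c)$ over them is at most $\min\{1,D\}\,dy$. This proves the assertion on the gap.
\end{proof}

\begin{lem}\label{block}
Let $i\in\{1,2\}$.
\begin{itemize}
\item[\rm(i)] If $q\in\spt m_i$ and $0\le p\le q$, then $G(q)-G(p)\le\sigma(q-p)$.
\item[\rm(ii)] Let $q$ lie in the closure of a gap with left endpoint $c$, and suppose that $\int_c^qm_i>0$. Then, for $0\le p\le c$,
$$\int_c^qm_i+G(q)-G(p)\le\sigma(q-p).$$
\end{itemize}
\end{lem}

\begin{proof}
The measure $n_j\,da\,dy$ vanishes on null sets and on $\{n_j=0\}$. So \eqref{support} implies that $\nu$-almost every path satisfies
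\begin{equation}\label{wake}
D(y(a))\ge\omega(a)\qquad\text{for a.e.\ }a\in(0,T).
\end{equation}
Fix such a path, of class $i$, and put $I=\int_{T'}^\theta m_i$. By Lemma \ref{dens} and \eqref{before}, $iI\le\mathcal D(y(T'))$. We claim that
\begin{equation}\label{onepath}
I+G(T')-G(p)\le\sigma(\theta-p)\qquad\text{for }0\le p\le T'.
\end{equation}
If $i=2$, the path has speed $2$ on $(p,T')$, and \eqref{wake} gives
$$2I+2(G(T')-G(p))\le\mathcal D(y(p))\le2\sigma(\theta-p).$$
If $i=1$, put $r=\max\{p,\tau\}\le T'$. The path has speed $2$ on $(p,r)$ and speed $1$ on $(r,T')$, so
\begin{align*}
I+G(T')-G(r)&\le\mathcal D(y(r))\le\sigma(\theta-r),\\
I+G(T')-G(r)+2(G(r)-G(p))&\le\mathcal D(y(p))\le\sigma(\theta-r)+2\sigma(r-p).
\end{align*}
The average of these two inequalities is \eqref{onepath}.

As $G$ is constant on $[T',\theta]$, \eqref{onepath} gives (i) for $q=\theta$. The values of $\theta$ for paths satisfying \eqref{wake} come arbitrarily close to every point of $\spt m_i$, so (i) follows by continuity. For (ii), apply \eqref{onepath} to paths with $\theta\in(c,q)$ tending to the essential supremum of $\{m_i>0\}\cap(c,q)$.
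\end{proof}

\begin{proof}[Proof of Lemma \ref{flux}]
Lemma \ref{dens} gives the densities and the bound $m_i+\omega\le1$. Fix $i$ and put $S=\spt m_i$. Differentiating Lemma \ref{block}(i) shows that $\omega\le\sigma$ almost everywhere on $S$. Hence, by Lemma \ref{dens},
\begin{equation}\label{onSE}
m_i+\omega\le\sigma\qquad\text{a.e.\ on }S\cap E.
\end{equation}

Let $p\in E$ and $q\in S$ with $p<q$. Let $R$ consist of $p$, $q$, the set $S\cap E\cap[p,q]$, and the point
$$r_J=\sup(S\cap J\cap[p,q])$$
for every gap $J$ that meets $S\cap[p,q]$. A limit of points $r_J$ from distinct gaps lies in $S\cap E$, so $R$ is closed. Moreover, $R\setminus\{p\}\subset S$ and $R\setminus E$ is countable. By \eqref{onSE}, $\int_R(m_i+\omega-\sigma)\le0$. To prove \eqref{flux1}, it remains to show that
\begin{equation}\label{component}
\int_{p'}^{q'}(m_i+\omega-\sigma)\le0
\end{equation}
for every component $(p',q')$ of $[p,q]\setminus R$.

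If $S\cap(p',q')=\emptyset$, this is Lemma \ref{block}(i). Otherwise, $S\cap(p',q')$ is disjoint from $E$ and so meets some gap $J$. Any such gap has $r_J>p'$, hence $r_J\ge q'$. It follows that $q'\in\overline J$ and that $J$ is unique. Also $p'\notin J$, since the only points of $R$ that can lie in $J$ are $r_J$ and $q$. Thus the left endpoint $c$ of $J$ satisfies $c\ge p'$, and $m_i=0$ almost everywhere on $(p',c)$. Now \eqref{component} follows from Lemma \ref{block}(ii). This proves \eqref{flux1}.

If $\nu\neq0$, then some $\spt m_i$ contains a point $q>0$, and $sq\le G(q)\le\sigma q$.

Finally, suppose that $\sigma\ge s$, $p\in E$ and $p\le q\le1$. The right side of \eqref{flux2} is at least $(\sigma-s)(q-p)\ge0$, so we may assume that $\int_p^qm_i>0$. With $q_0=\max(S\cap[p,q])$, \eqref{flux1} gives
$$\int_p^qm_i\le\sigma(q_0-p)+G(p)-sq_0\le\sigma(q-p)+G(p)-sq.$$
This is \eqref{flux2}.
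\end{proof}

\end{document}
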